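\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
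\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathbb O}

\begin{document}
\title{Bounded multiplicity in restricting small representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the restriction of an irreducible representation of a $p$-adic reductive group to a reductive subgroup has uniformly bounded multiplicities whenever the subgroup acts coisotropically on the wave front set. The prime $p$ is arbitrary, and covering groups are allowed. In particular, a minimal representation has bounded multiplicities for every symmetric pair, and so does the tensor product of two minimal representations.
\end{abstract}

\section{Statement of main results}
\label{sec:intro}

This article takes up the bounded multiplicity problem for restrictions, which was studied for real groups in \cite{Ki,K,K23,KO}, in the following setting:
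\begin{enumerate}
\item[$\cdot$] $F$ is a finite extension of $\mathbb Q_p$, with no condition on $p$;
\item[$\cdot$] $\bG\supset\bG'$ are connected reductive groups over $F$;
\item[$\cdot$] $G$ is $\bG(F)$ or a finite central topological extension of it, and $G'$ is the inverse image of $\bG'(F)$.
\end{enumerate}
Write $\Irr(G)$ for the set of irreducible smooth complex representations of $G$. For $\Pi\in\Irr(G)$ put
\[
 m(\Pi|_{G'}):=\sup_{\pi\in\Irr(G')}\dim\Hom_{G'}(\Pi,\pi).
\]
Whether this number is finite depends only on the commensurability class of $G'$, because induction and restriction along a subgroup of finite index give representations of bounded length.

The size of $\Pi$ is read off from its character. Near $0$ in the Lie algebra $\fg$ one has the Harish-Chandra--Howe expansion
\begin{equation}
\label{eq:HC}
 \Theta_\Pi\circ\exp=\sum_{\mathcal O}c_{\mathcal O}\,\widehat\mu_{\mathcal O},
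\end{equation}
where $\mathcal O$ runs over the nilpotent coadjoint orbits and $\mu_{\mathcal O}$ is the invariant measure on $\mathcal O$ (see \cite{HC}, and \cite{Li} for coverings). The \emph{wave front set} $Z(\Pi)$ is the Zariski closure of the union of the orbits with $c_{\mathcal O}\ne0$. Each irreducible component of $Z(\Pi)$ is the closure of a nilpotent $\bG$-orbit $\OO$ defined over $F$, and $\OO$ is a symplectic variety.

\begin{definition}
The action of $\bG'$ on $\OO$ is \emph{coisotropic} if, at every point of a dense open subset, the tangent space to the $\bG'$-orbit contains its symplectic orthogonal. The action on $Z(\Pi)$ is coisotropic if this holds for the open orbit of each component.
\end{definition}

This condition can be checked over $\mathbb C$. Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $\Pi\in\Irr(G)$. If $\bG'$ acts coisotropically on $Z(\Pi)$, then $m(\Pi|_{G'})<\infty$.
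\end{theorem}

Suppose now that $\bG$ is absolutely simple, and let $\OO_{\min}$ be its minimal nilpotent orbit. The infinite-dimensional representations of smallest possible Gelfand--Kirillov dimension are those with $Z(\Pi)=\overline{\OO}_{\min}$. Minimal representations are of this kind. For them we obtain the $p$-adic counterparts of the bounded multiplicity theorems of Kobayashi \cite[Sect.~1]{K}.

\begin{theorem}
\label{thm:sym}
If $Z(\Pi)=\overline{\OO}_{\min}$, then $m(\Pi|_{G'})<\infty$ whenever $\bG'$ is the identity component of the fixed point group of an $F$-involution of $\bG$.
\end{theorem}

\begin{theorem}
\label{thm:tensor}
If $Z(\Pi_1)=Z(\Pi_2)=\overline{\OO}_{\min}$, then
\[
 \sup_{\pi\in\Irr(G)}\dim\Hom_G(\Pi_1\otimes\Pi_2,\pi)<\infty .
\]
\end{theorem}

Theorem \ref{thm:main} also applies to subgroups that are not symmetric.

\begin{example}
\label{ex:theta}
(1) Let $\bG'\subset Sp(V)$ act coisotropically on $V$. Such representations were classified by Knop \cite{Kn06}; they include the $56$-dimensional representation of $E_7$ and the binary cubics for $SL_2$. Then the Weil representation has bounded multiplicities on restriction to $G'$.

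(2) Let $\Pi$ be the minimal representation of $E_8(F)$. Then
\[
 \dim\Hom_{G_2\times F_4}(\Pi,\pi_1\boxtimes\pi_2)
\]
is bounded independently of the irreducible representations $\pi_1$ and $\pi_2$.
\end{example}

\begin{remark}
The bound in Theorem \ref{thm:main} is not effective, and it may depend on $F$. We do not prove the converse of the theorem, and we do not treat fields of positive characteristic.
\end{remark}

Section \ref{sec:back} reviews earlier work and describes the method. Section \ref{sec:types} concerns the representations of the subgroup, and Section \ref{sec:geom} the geometry of coisotropic actions. The theorems are proved in Section \ref{sec:proof}.

\section{Background and motivation}
\label{sec:back}

\subsection{Real groups}

Kobayashi and Oshima \cite{KO} showed that the multiplicities for a pair of real reductive groups are bounded over \emph{all} irreducible $\Pi$ and $\pi$ exactly when $(G_{\mathbb C}\times G'_{\mathbb C})/\operatorname{diag}G'_{\mathbb C}$ is spherical. Few pairs satisfy this condition. For other pairs one restricts the size of $\Pi$, and Kitagawa \cite{Ki} proved that $m(\Pi|_{G'})$ is finite if $G'_{\mathbb C}$ acts coisotropically on the associated variety of the annihilator of $\Pi$. Kobayashi obtained his results on minimal representations by combining that theorem with the following one.

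\begin{fact}[{\cite[Sect.~3]{K}}]
\label{fact:K}
Let $G_{\mathbb C}$ be a connected complex simple Lie group. Every symmetric subgroup acts coisotropically on $\OO_{\min}$, and $G_{\mathbb C}$ acts coisotropically on $\OO_{\min}\times\OO_{\min}$.
\end{fact}

Aizenbud and Gourevitch \cite{AG} gave related geometric conditions for finite and bounded multiplicities of small representations, and asked for non-archimedean analogues. The real proofs use enveloping algebras and $\mathcal D$-modules, which do not act on smooth $p$-adic representations. Theorem \ref{thm:main} is the $p$-adic analogue of Kitagawa's theorem.

\subsection{$p$-adic groups}

Multiplicity one is known for the Gan--Gross--Prasad pairs \cite{AGRS,Wa}, for classical theta correspondences \cite{GT,LST}, and for some exceptional theta correspondences \cite{GS}. These proofs use special features of each case.

For functions on homogeneous spaces, finite multiplicity was proved by Delorme \cite{De} for symmetric spaces, and by Sakellaridis and Venkatesh \cite{SV} for wavefront spherical varieties of split groups. Uniform boundedness for spherical varieties is conjectured in \cite{AA}, and Dagan \cite{Da} proved it for symmetric spaces when $p$ is large. These results concern homogeneous spaces, whereas a nilpotent orbit need not be related to any cotangent bundle. We know of no earlier general bound for restrictions of small representations, even for large $p$.

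\subsection{The method}

We argue by contradiction, using an ultraproduct $\pi$ of representations of $G'$ whose multiplicities tend to infinity. There are three steps.

First, $\pi$ contains a character of a compact open subgroup $J$ with bounded multiplicity. The group $J$ is modelled on the groups of Yu \cite{Yu}, but no tameness is needed. The bound adapts Bernstein's proof of uniform admissibility \cite{Be}.

Second, a homomorphism $T\colon\Pi\to\pi$ has a support in $G$: the set of $g$ for which $T\circ\Pi(g)$ is non-zero between two fixed finite-dimensional spaces. We minimize a norm function on this support. At a minimum a certain vector must be semistable. This descent resembles the construction of minimal $K$-types by Moy and Prasad \cite{MP}. The use of the orbit method to localize vectors in restriction problems follows \cite{Ho,NV}.

Third, we choose the norm function so that the semistable points lie in finitely many cosets. Only this step uses the coisotropic hypothesis. It draws on Knop's description of the Hamiltonian flows of invariant functions as torus actions \cite{Kn94}.

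\section{Types for the subgroup}
\label{sec:types}

\subsection{Generalities}

From now on we write $\bH=\bG'$ and $H=G'$. Let $\mathfrak o$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and normalize $|p|=1/p$. Fix an additive character $\psi$ of conductor $\mathfrak o$. The trace form $\langle\ ,\ \rangle$ of a faithful representation identifies $\fg$ and $\fh$ with their duals. Let $\pr\colon\fg\to\fh$ be the orthogonal projection. We write $gY$ for the adjoint action and $\cA^\perp$ for the dual of a lattice $\cA$.

We exponentiate only elements of a fixed small lattice and their conjugates. In a covering of degree $n$, $\exp Y$ means the $n$-th power of any lift of $\exp(Y/n)$. This commutes with conjugation, and it agrees with a splitting of the covering near the identity.

For a small lattice $\cA$ in $\fg$ or $\fh$, and $\xi$ in the same Lie algebra, consider the operator
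\[
 e(\cA,\xi):=\int_{\cA}\psi(-\langle\xi,Y\rangle)\exp(Y)\,dY\qquad(\operatorname{vol}\cA=1)
\]
on smooth representations. Fourier inversion gives
\begin{equation}
\label{eq:fourier}
 e(\cA,\xi)=\sum_{\eta\in\cA^\perp/\cB^\perp}e(\cB,\xi+\eta)\qquad\text{for }\cA\subset\cB .
\end{equation}
Call $(\cA,\xi)$ a \emph{type} if $[\cA,\cA]\subset p^2\cA$ and $\langle\xi,[\cA,\cA]\rangle\subset p^2\mathfrak o$. Then $\exp\cA$ is a group, $\exp Y\mapsto\psi(\langle\xi,Y\rangle)$ is a character of it, and $e(\cA,\xi)$ is the projector onto the eigenspace.

Let $(\cA,\kappa)$ and $(\cB,\xi)$ be types for $H$ and $G$, and let $T\in\Hom_H(\Pi,\pi)$. Then
\begin{equation}
\label{eq:intertwine}
 e(\cA,\kappa)\,T\,g\,e(\cB,\xi)\ne0\ \Longrightarrow\
 \kappa+\cA^\perp\text{ meets }\pr\bigl(g(\xi+\cB^\perp)\bigr).
\end{equation}
Indeed the two characters must agree on $\exp(\cA\cap g\cB)$, and the dual of $\cA\cap g\cB$ is $\cA^\perp+\pr(g\cB^\perp)$. We also use \eqref{eq:intertwine} with $G=H$ and $T=1$.

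\begin{fact}[\cite{Ke}]
\label{fact:HM}
Let a reductive group over a field of characteristic $0$ act linearly on $E$. Let $E_0$ be an invariant subspace and $y\in E$. If every invariant polynomial that vanishes on $E_0$ vanishes at $y$, then there is a cocharacter $\nu$, defined over the ground field, such that $\lim_{t\to0}\nu(t)y$ exists and lies in $E_0$.
\end{fact}

Fix a non-principal ultrafilter on $\mathbb N$. An object is \emph{internal} if it is the ultraproduct of a sequence, and \emph{standard} if the sequence is constant. Ordinary theorems apply termwise to internal objects. We use two further principles, for which see \cite{Go}.
\begin{enumerate}
\item[$\cdot$] \emph{Saturation}: an internal set covered by countably many internal sets is covered by finitely many of them.
\item[$\cdot$] \emph{Overspill}: an internal property of all large standard integers holds for some unbounded integer.
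\end{enumerate}

Let $\FF\subset\KK$ be the ultrapowers of $F\subset\mathbb C_p$. We write $a\lesssim b$ if $a/b$ is bounded by a standard constant, and $a\asymp b$ if $a\lesssim b\lesssim a$. The bounded elements of $\FF$ form a valuation ring $R\supset F$. Its maximal ideal $\fm$ consists of the infinitesimal elements, and its residue field is $F$. In the same way $\KK$ is an algebraically closed valued field with residue field $\mathbb C_p$. The word \emph{valuation} always refers to these valuations, whose residue characteristic is $0$.

We put $V_R=V\otimes_FR$ for an $F$-vector space $V$, and denote residues by a bar; $\overline{\FF}\subset\KK$ is the algebraic closure of $\FF$. We extend $R$-lattices to larger valuation rings without changing their names. Every $R$-lattice is $R\cA$ for an internal $\mathfrak o$-lattice $\cA$, and then $\cA\supset\fm\cA$.

\subsection{Regular pairs}

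A \emph{regular pair} $(\bL,\lambda)$ consists of the centralizer $\bL$ of an $F$-torus in $\bH$ and a central element $\lambda\in\fl\otimes\FF$, such that all eigenvalues of $\ad\lambda$ on $\fu:=\fl^\perp\subset\fh$ are unbounded. Let $L$ be the inverse image of $\bL(F)$ in $H$.

Decompose $\fu=\bigoplus\fu_i$ according to the orbits of $\operatorname{Gal}(\overline F/F)\times\{\pm1\}$ on the weights of the centre of $\fl$. The eigenvalues of $\ad\lambda$ on $\fu_i$ have a common absolute value $t_i$. Choose $a_i\in\FF$ with $|a_i|^2t_i\asymp1$, and put
\[
 \cU:=\bigoplus_ia_i\fu_{i,R},\qquad \cJ:=\fl_R\oplus\cU .
\]
The dual $R$-lattice of $\cJ$ is $\cJ^*=\fl_R\oplus[\lambda,\cU]$. For $\kappa\in\lambda+\cJ^*$ we write $\bar\kappa$ for the residue of $\kappa-\lambda$ in $\cJ^*/\fm\cJ^*$.

\begin{lemma}
\label{lem:cross}
\begin{enumerate}
\item[\rm(1)] One has $[\cU,\cU]\subset\fm\cJ$, $[\cJ,\cJ]\subset\cJ$ and $[\cJ,\lambda+\cJ^*]\subset\cJ^*$. Both $L$ and $\exp\cU$ preserve $\cJ$ and $\lambda+\cJ^*$.
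\item[\rm(2)] Let $\kappa=\lambda+\kappa_0+\kappa_1$, with $\kappa_0\in\fl_R$ and $\kappa_1\in[\lambda,\cU]$, over $\FF$ or $\KK$. There are $Y\in\cU$ and $\eta\in\fl_R$ with $\exp(Y)\kappa=\lambda+\eta$. They satisfy
\[
 Y\equiv(\ad\lambda)^{-1}\kappa_1\bmod\fm\cU,\qquad
 \eta\equiv\kappa_0+\tfrac12[Y,\kappa_1]_{\fl}\bmod\fm\fl_R .
\]
\item[\rm(3)] Over any algebraically closed valued extension of $\FF$, an element of $\bH$ that maps one point of $\lambda+\fl_R$ to another lies in $\bL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $[\fu_i,\fu_j]$ has a component in $\fu_k$, then $t_k\le\max(t_i,t_j)$. Hence $|a_ia_j/a_k|\lesssim\min(t_i,t_j)^{-1/2}$, which is infinitesimal. The $\fl$-component is infinitesimal because each $a_i$ is. This proves the first inclusion. The others follow from it and from duality. For $Y\in\cU$ we also see that $(\ad Y)^2$ is infinitesimal on $\cJ$ and on $\cJ^*$. So the exponential series gives
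\begin{equation}
\label{eq:expY}
 \exp(Y)\kappa\equiv\kappa+[Y,\lambda]+\bigl[Y,\kappa_1+\tfrac12[Y,\lambda]\bigr]_{\fl}\pmod{\fm\cJ^*}.
\end{equation}

(2) By \eqref{eq:expY}, the $\fu$-component of $\exp(Y)\kappa$ vanishes if and only if $Y=(\ad\lambda)^{-1}\kappa_1+\varepsilon(Y)$. Here $\varepsilon$ is a power series that is infinitesimal, together with its derivative, on any internal ball in $\cU$. The contraction principle gives a solution, and \eqref{eq:expY} gives $\eta$.

(3) Conjugate the semisimple parts of the two points by $\bL$ into a Cartan subalgebra $\mathfrak t\subset\fl$. They then lie in $\lambda+\mathfrak t_R$, and their centralizers lie in $\bL$. So the given element is in $\bL w\bL$ for some $w$ in the Weyl group with $w\lambda-\lambda\in\mathfrak t_R$. The quotient of $\mathfrak t$ by $\mathfrak t_R$ is a direct sum of copies of the rational reflection representation. In it the stabilizer of $\lambda$ is generated by the reflections that fix $\lambda$. These are the reflections in the roots of $\bL$.
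\end{proof}

\subsection{Types of bounded multiplicity}

In this subsection $\pi$ is an ultraproduct of irreducible representations of $H$.

\begin{proposition}
\label{prop:exist}
There are a regular pair $(\bL,\lambda)$ and an internal type $(\cA,\lambda)$ with $R\cA=\cJ$ and $e(\cA,\lambda)\pi\ne0$.
\end{proposition}

\begin{proof}
We first work with an ordinary irreducible representation. By Kirillov theory \cite{Ho,BS}, there is a lattice $\cL_0\subset\fh$ such that every irreducible character of a fixed compact open subgroup, pulled back to $\cL_0$ by $\exp$, is a positive combination of additive characters. (For $p=2$ take twice a uniform Lie lattice.) Thus $\tr e(\cL_0,\xi)\ge0$ for all $\xi$. Let $\Sigma$ be the set of $\xi$ where this trace is positive. By \eqref{eq:fourier}, for $\cA\subset\cL_0$,
\begin{equation}
\label{eq:Sigma}
 \tr e(\cA,\xi)>0\iff\xi+\cA^\perp\text{ meets }\Sigma .
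\end{equation}
Hence $\Sigma\ne\emptyset$. Since traces are invariant under conjugation, $h\xi+(\cL_0\cap h\cL_0)^\perp$ meets $\Sigma$ for all $\xi\in\Sigma$ and $h\in H$.

Consider the representation $\End(\bigwedge\fh)$ of $\bH$, with the maximum norm on matrix entries, and fix homogeneous generators $f$ of its invariants. By Fact \ref{fact:HM} and compactness, there are $\epsilon>0$ and a finite set $\Omega\subset H$ with the following property. If $w\ne0$ and $|f(w)|\le\epsilon\|w\|^{\deg f}$ for all $f$, then $\|hw\|<\|w\|$ for some $h\in\Omega$.

Choose $c\in F^\times$ with $\|c\ad\eta\|<1$ for all $\eta\in(\cL_0\cap h\cL_0)^\perp$ and $h\in\Omega$. Put $w(\xi)=\bigoplus_{j\ge0}\bigwedge^j(c\ad\xi)$. Expanding minors shows that $\|w(\xi+\eta)\|=\|w(\xi)\|$ for such $\eta$. So if $\xi\in\Sigma$ minimizes $\|w(\xi)\|$, then $|f(w(\xi))|>\epsilon\|w(\xi)\|^{\deg f}$ for some $f$. The left side depends only on the conjugacy class of the semisimple part of $\xi$. Evaluating it on a Cartan subalgebra, we get
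\begin{equation}
\label{eq:normal}
 \max_j\Bigl\|\bigwedge\nolimits^j\ad\xi\Bigr\|\le C\prod_\alpha\max(1,|\alpha|),
\end{equation}
where $\alpha$ runs over the eigenvalues of $\ad\xi$, and $C$ does not depend on the representation.

Now pass to the ultraproduct. Write $\fh\otimes\FF=\fl'\oplus\fu'$, where $\ad\xi$ has bounded eigenvalues on $\fl'$ and unbounded ones on $\fu'$. Over $\overline{\FF}$ the space $\fl'$ is a Levi subalgebra. Let $r=\dim\fu'$ and $\delta=\det(\ad\xi|_{\fu'})$. By \eqref{eq:normal}, the operator $\delta^{-1}\bigwedge^r\ad\xi$ is bounded. It has the simple eigenvalue $1$, and its other eigenvalues are infinitesimal. So its spectral projector onto the line $\bigwedge^r\fu'$ is bounded. This means that $\fh_R=(\fl'\cap\fh_R)\oplus(\fu'\cap\fh_R)$. Applying \eqref{eq:normal} on $\bigwedge^r\fu'\otimes\fl'$ shows that $\ad\xi$ is bounded on $\fl'$.

The orthogonal projectors onto Levi subalgebras form finitely many $\bH$-orbits in $\End\fh$. These orbits are closed, because each projector is fixed by a maximal torus. Their $F$-points form finitely many open and closed $H$-orbits, and a compact subset of such an orbit is the image of a compact subset of $H$. The projector onto $\fl'$ is bounded, so $\fl'=h(\fl\otimes\FF)$ with $h$ bounded and $\fl$ standard.

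Thus $h^{-1}\xi=\lambda+\xi_0$, where $(\bL,\lambda)$ is a regular pair and $\xi_0\in\fl_R$. Take an internal lattice spanning $\cJ$, and let $\cA$ be its multiple by a large standard power of $p$. Then $(\cA,\lambda)$ is a type, $h\cA\subset\cL_0$ and $\xi_0\in\cA^\perp$. By \eqref{eq:Sigma}, $\tr e(\cA,\lambda)=\tr e(h\cA,\xi)>0$.
\end{proof}

\begin{proposition}
\label{prop:dim}
Let $(\bL,\lambda)$ be a regular pair and $(\cA,\lambda)$ an internal type with $R\cA=\cJ$. Then $e(\cA,\lambda)\pi$ has bounded dimension.
\end{proposition}

\begin{proof}
Fix a maximal split torus of $\bL$, and let $K_L\subset L$ be the inverse image of a special maximal compact subgroup adapted to it. A sublattice of finite index in the cocharacter lattice, evaluated at $\varpi$, lifts to a free abelian group $A\subset L$. The Cartan decomposition gives $L=\bigcup_iK_LAc_iK_L$, a finite union.

Each of $\fl$ and $\fu_i$ contains a $K_L$-stable lattice which is the sum of its $A$-weight spaces. This holds because the building of $\bL$ maps equivariantly to the building of norms on any representation, taking the apartment of our torus into an apartment adapted to its weight spaces \cite{La}. Call these lattices $\cL$ and $\cL_i$. We may shrink $\cA$, so we assume
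\[
 \cA=p^{s}\cL\oplus\cU_1,\qquad\cU_1=p^{s'}\bigoplus a_i\cL_i ,
\]
with $s'$ a large standard integer and $s$ a standard integer that is large in terms of $s'$.

Put $e=e(\cA,\lambda)$, $E=e\pi$ and $\cU_2=\{Y\in\fu\otimes\FF:[Y,\lambda]\in\cU_1^\perp\}$. By Lemma \ref{lem:cross}(1) and \eqref{eq:expY}, the elements of $K_L$ and of $\exp\cU_2$ preserve $\cA$ and $\lambda+\cA^\perp$. So they commute with $e$. They lie in a bounded number of cosets of $\exp\cA$. If $ehe\ne0$, then \eqref{eq:intertwine} and Lemma \ref{lem:cross}(2),(3) show that $h$ lies in $\exp(\cU_2)L\exp(\cU_2)$. By irreducibility the operators $ehe$ span $\End E$.

Choose a standard $N$ with $c_i^{-1}\varpi^N\cA\subset\cA$ for all $i$. For a weight $\beta$ of $A$ on $\fh$, let $\varpi^{\beta(a)}$ be the scalar by which $a$ acts. Partition $A$ by recording, for each $\beta$, whether $\beta(a)\ge N$, or $\beta(a)\le-N$, or the exact value of $\beta(a)$ in between. Each part is the set of lattice points of a rational polyhedron. It is therefore a finite union of sets $bC$, where $C$ is the finitely generated monoid of lattice points in the recession cone.

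Write $\cA=\cA^+\oplus\cA^0\oplus\cA^-$ according to the signs of the weights on the relative interior of this cone. Then $\exp\cA=\exp\cA^+\exp\cA^0\exp\cA^-$, and correspondingly $e=e^+e^0e^-$. For $a\in C$ we have $a\cA^+\subset\cA^+$ and $a$ centralizes $\cA^0$, so $eae^+e^0=ea$. If $c\in C$ or $c=bc_i$, then $c^{-1}\cA^-\subset\cA$, so $e^-ce=ce$. (All these elements fix $\lambda$.) Hence
\[
 (eae)(ece)=e\,ac\,e .
\]
It follows that $\End E$ is the sum of a bounded number $M$ of subspaces $\omega\,\mathcal C\,\omega'$. Here $\omega,\omega'\in\End E$, and $\mathcal C$ is a commutative algebra with a bounded number $l$ of generators. Put $n=\dim E$. By \cite[Lemma 4.10]{BZ} such an algebra has dimension at most $n^{2-2^{1-l}}$. So $n^{2^{1-l}}\le M$.
\end{proof}

\section{Coisotropic actions and semistability}
\label{sec:geom}

This section involves no smooth representations. Fix a regular pair $(\bL,\lambda)$, and let $Z$ be a finite union of closures of nilpotent $\bG$-orbits defined over $F$. Put $\fj=\cJ\oplus\fg_R$. The group $\bH\times\bG$ acts on $\bG$ by $(h,\gamma)g=hg\gamma^{-1}$. Let $\Gamma=\exp\cA$, where $\cA$ is a small internal lattice with $R\cA=\fj$ and $[\cA,\cA]\subset p^2\cA$.

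\subsection{Generalities: states and gauges}

A \emph{state at} $g\in\bG(\KK)$ is a pair $(\kappa,\xi)$ over $\KK$ with
\[
 \xi\in\fg_R,\qquad\kappa\in\lambda+\cJ^*,\qquad\kappa=\pr(g\xi).
\]
A \emph{gauge} consists of a representation $V$ of $\bH\times\bG$ over $F$, an equivariant morphism $v\colon\bG\to V$ one of whose coordinates is a non-zero constant, and a $\fj$-stable $R$-lattice $\Lambda\subset V\otimes\FF$. We denote the gauge by $v$. The lattice defines a norm $\|v(g)\|$ up to bounded factors. Dividing $v(g)$ by a scalar of that size and reducing gives a non-zero vector $\bar v(g)\in\bar\Lambda$, defined up to a scalar. Tensor products of gauges are gauges, and their norms multiply.

The lattice $\Lambda$ is a module over $\mathcal S\otimes_FR$, where $\mathcal S$ is the semisimple algebra spanned by $\bL\times\bG$ in $\End V$. As $R$ is local with residue field $F$, we can identify $\Lambda$ with $V_R$ equivariantly for $\bL\times\bG$. An element $Y\in\cU$ preserves $\Lambda$ and has infinitesimal eigenvalues. So $\exp Y$ preserves $\Lambda$, and it acts on $\bar\Lambda$ by a polynomial in $\bar Y$.

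Given a state at $g$, take $u=\exp Y$ and $\eta$ as in Lemma \ref{lem:cross}(2). Then $(\lambda+\eta,\xi)$ is a state at $ug$, and $\|v(ug)\|\asymp\|v(g)\|$.

\begin{definition}
The state is \emph{$v$-semistable} if some $(\bL\times\bG)$-invariant polynomial on $\bar\Lambda\oplus\fl\oplus\fg$, homogeneous of positive degree in the first variable, is non-zero at $(\bar v(ug),\bar\eta,\bar\xi)$.
\end{definition}

For fixed $g$ this triple is a polynomial function of $(\bar\kappa,\bar\xi)$. So semistability is a Zariski open condition on $(\bar\kappa,\bar\xi)$.

Call two states, at $g$ and $g'$, \emph{conjugate} if there are two $\FF$-embeddings of $\KK$ into one algebraically closed valued field under which $g\xi$ and $g'\xi'$ become $\bH$-conjugate.

\begin{lemma}
\label{lem:gauge}
\begin{enumerate}
\item[\rm(1)] Let $g,g'\in\bG(\FF)$. If a $v$-semistable state at $g$ is conjugate to a state at $g'$, then $\|v(g)\|\lesssim\|v(g')\|$.
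\item[\rm(2)] For gauges $v_1,v_2$ there is $a\ge1$ such that every state that is semistable for $v_1^{\otimes a}\otimes v_2$ is semistable for $v_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replace $g,g'$ by $ug,u'g'$, so that $\kappa=\lambda+\eta$ and $\kappa'=\lambda+\eta'$. Let $g\xi=hg'\xi'$. Then $h\kappa'=\kappa$, so $h\in\bL$ by Lemma \ref{lem:cross}(3). With $\gamma=g^{-1}hg'$, the element $(h,\gamma)$ maps $(v(g'),\eta',\xi')$ to $(v(g),\eta,\xi)$. Let $f$ be an invariant over $F$, of degree $r>0$ in the first variable, that exhibits semistability. Then
\[
 \|v(g)\|^r\asymp|f(v(g),\eta,\xi)|=|f(v(g'),\eta',\xi')|\lesssim\|v(g')\|^r .
\]

(2) Suppose a state is not $v_1$-semistable. By Fact \ref{fact:HM} there is a cocharacter for which $\bar v_1$ has only positive weights and $(\bar\eta,\bar\xi)$ has only non-negative weights. After conjugation into a fixed maximal torus, this is one of finitely many systems of inequalities. So the cocharacter can be taken from a finite list. Let $a$ exceed the absolute values of all weights of these cocharacters on $V_2$. Then the same cocharacter contracts $\bar v_1^{\otimes a}\otimes\bar v_2$ to $0$.
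\end{proof}

\subsection{Generic states}

Let $\OO$ be the open orbit in a component of $Z$. A state at $g\in\bG(\FF)$ is \emph{generic over $\OO$} if $\xi\in\OO(\KK)$ and the coordinates of $(\bar\kappa,\bar\xi)$ generate a field of transcendence degree $\dim\OO$ over $F$. In that case $g\xi$ is a generic point of $\OO$ over $\FF$, so the state defines a valuation on the function field $\FF(\OO)$. The \emph{class} of the state is the orbit $\OO$ together with the restriction of this valuation to $\FF(\OO)^{\bH}$.

Two generic states of the same class are conjugate. To see this, amalgamate two copies of the valued field $\KK$ over $\FF(\OO)^{\bH}$, and use Rosenlicht's theorem that rational invariants separate generic orbits.

\begin{proposition}
\label{prop:classes}
If $\bH$ acts coisotropically on $\OO$, then the generic states over $\OO$ fall into finitely many classes.
\end{proposition}

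\begin{proof}
\emph{Step 1: data independent of the state.}
Let $\mathbb E$ be an algebraic closure of $\overline{\FF}(\OO)$. Let $x\in\OO(\mathbb E)$ be the generic point, and put $\kappa=\pr x$. Fix a Cartan subalgebra $\mathfrak t\subset\fl$ and write
\[
 \kappa=h(\tau+n),\qquad h\in\bH(\mathbb E),\quad\tau\in\mathfrak t\otimes\mathbb E,
\]
where $n$ is a nilpotent element, defined over $\overline F$, of the centralizer of $\tau$ in $\fh$. Let $\mathfrak z\subset\mathfrak t$ be the centre of that centralizer.

The derivations $\partial$ of $\mathbb E/\overline{\FF}$ correspond bijectively to the tangent vectors $\partial x\in[\fg,x]$. We have $\partial\kappa=[(\partial h)h^{-1},\kappa]+h\,\partial\tau$, and hence
\begin{equation}
\label{eq:dtau}
 \langle\partial\tau,S\rangle=\langle\partial x,hS\rangle\qquad(S\in\mathfrak z).
\end{equation}
If $\partial\tau=0$, then $\partial x\in[\fh,x]+\ker\pr$. On the tangent space, $\ker\pr$ is the symplectic orthogonal of $[\fh,x]$. The action is coisotropic, so $\partial x\in[\fh,x]$, and $\partial$ kills $\FF(\OO)^{\bH}$. Therefore $\FF(\OO)^{\bH}$ lies in a finite extension of $\overline{\FF}(\tau)$. A valuation has finitely many prolongations to a finite extension. So it suffices to show that only finitely many valuations of $\overline{\FF}(\tau)$ occur.

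Decompose $x=\sum x_\beta$ into non-zero weight vectors, $[hS,x_\beta]=\beta(S)x_\beta$ for $S\in\mathfrak z$. Let $\mathfrak a\subset\mathfrak z$ be the span of these weights $\beta$. If $S$ is orthogonal to $\mathfrak a$, then $hS$ commutes with $x$, so the right side of \eqref{eq:dtau} vanishes. Hence $\tau\in\tau_0+\mathfrak a$ for some $\tau_0$ defined over $\overline{\FF}$.

For $Y\in\fh\otimes\mathbb E$ define $\partial_Y$ by $\partial_Yx=[Y,x]$. Then $\partial_Y\tau=0$ by \eqref{eq:dtau}. So $(\partial_Yh)h^{-1}-Y$ centralizes $\kappa$, and hence $h\mathfrak z$. It follows that
\begin{equation}
\label{eq:equiv}
 \partial_Yx_\beta=[Y,x_\beta].
\end{equation}

\emph{Step 2: a Cauchy estimate.}
Take a generic state at $g$, and embed $\mathbb E$ in $\KK$ over $\overline{\FF}$ so that $x=g\xi$. Call $\partial$ \emph{bounded} if $\partial\kappa\in\cJ^*$ and $\partial\xi\in\fg_R$. We claim that
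\begin{equation}
\label{eq:cauchy}
 |\partial y|\lesssim|y|\qquad\text{for all }y\in\mathbb E\text{ and all bounded }\partial .
\end{equation}
Choose $\dim\OO$ coordinates $y_i$ of $(\kappa-\lambda,\xi)$, in a basis of $\cJ^*\oplus\fg_R$, whose residues are algebraically independent. The field $\overline{\FF}(y_i)$ carries the Gauss valuation, and each $\partial/\partial y_i$ preserves its valuation ring. Its value group is divisible and its residue characteristic is $0$, so its algebraic closure $\mathbb E$ is unramified over it. Thus the valuation ring of $\mathbb E$ is a strict henselization, and each $\partial/\partial y_i$ preserves this ring too. A bounded derivation is a combination of the $\partial/\partial y_i$ with bounded coefficients. Every non-zero element of $\mathbb E$ is a constant times a unit, so \eqref{eq:cauchy} follows.

\emph{Step 3: for each $\beta$ there is a bounded $\partial$ with $\partial\tau=\beta$.}
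Let $P$ be the coordinate on $\fg$, in a standard basis, for which $|P(x_\beta)|$ is largest. By \eqref{eq:cauchy}, the linear form $\partial\mapsto\partial P(x_\beta)/P(x_\beta)$ is bounded on the bounded derivations. These form a saturated submodule of $\cJ^*\oplus\fg_R$, so the form extends to a bounded form on that lattice. Thus there are $X\in\cJ$ and $X'\in\fg_R$ with
\[
 \partial P(x_\beta)/P(x_\beta)=\langle\partial x,X+gX'\rangle\qquad\text{for all }\partial .
\]
Now define $\partial$ by $\partial x=[x,gX']$. Then $\partial\xi=[\xi,X']$ is bounded. For $Y\in\fh\otimes\mathbb E$, the last formula applied to $\partial_Y$ and \eqref{eq:equiv} give
\[
 \langle\partial x,Y\rangle=\langle[Y,x],gX'\rangle
 =\frac{P([Y,x_\beta])}{P(x_\beta)}-\langle[Y,\kappa],X\rangle .
\]
This is bounded for $Y\in\cJ$, by the choice of $P$ and Lemma \ref{lem:cross}(1). So $\partial$ is bounded. For $Y=hS$ it equals $\beta(S)$, so $\partial\tau=\beta$ by \eqref{eq:dtau}.

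\emph{Step 4: conclusion.}
By Lemma \ref{lem:cross}(2), $\tau\in w\lambda+\mathfrak t_R$ for some $w$ in the Weyl group. For each $w$ that occurs, fix an $\overline{\FF}$-point $\tau_w$ of $(\tau_0+\mathfrak a)\cap(w\lambda+\mathfrak t_R)$. Let $Q$ be a polynomial on $\tau_0+\mathfrak a$ over $\overline{\FF}$. By Steps 2 and 3, every partial derivative of $Q$ at $\tau$, of any order, is $\lesssim|Q(\tau)|$. Since $\tau-\tau_w$ is bounded, Taylor's formula shows that $|Q(\tau)|$ has the size of the largest Taylor coefficient of $Q$ at $\tau_w$. So the valuation of $\overline{\FF}(\tau)$ depends only on $w$.
\end{proof}

The states that arise from representations are only infinitesimally close to $Z$. The next gauge lets us replace them by generic states. The stabilizer of $g$ in $\fh\oplus\fg$ is $\{(Y,g^{-1}Y):Y\in\fh\}$. For a basis $Y_i$ of $\fh$ put
\[
 v_0(g):=\bigwedge_i(Y_i,g^{-1}Y_i)\in\bigwedge\nolimits^{\dim\fh}(\fh\oplus\fg),\qquad
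 \Lambda:=\bigwedge\nolimits^{\dim\fh}\fj .
\]
This is a gauge: its component in $\bigwedge^{\dim\fh}\fh$ is constant.

\begin{proposition}
\label{prop:lift}
Let $g\in\bG(\FF)$ carry a state with $\bar\xi\in Z$ that is semistable both for $v_0$ and for a gauge $v$. Then $g$ carries a $v$-semistable generic state.
\end{proposition}

\begin{proof}
Let $\mathfrak s\subset\bar\fj$ be the reduction of the stabilizer of $g$, and let $\mathfrak n=\mathfrak s\cap\fg$. Then $\mathfrak s$ is a subalgebra with Pl\"ucker vector $\bar v_0(g)$. We claim that
\begin{equation}
\label{eq:transv}
 \mathfrak n\cap\fg_{\bar\xi}=0,
\end{equation}
where $\fg_{\bar\xi}$ is the centralizer of $\bar\xi$. Replacing $g$ by $ug$ does not change $\mathfrak n$, so for this claim we may assume $\kappa=\lambda+\eta$.

For every $(Y',Y'')\in\mathfrak s$, the element $Y''$ has the same characteristic polynomial, in a faithful representation of $\bG$, as the $\fl$-component of $Y'$. This is a closed $\bG$-invariant condition on subspaces of $\bar\fj$.

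Suppose $0\ne Y\in\mathfrak n\cap\fg_{\bar\xi}$. The condition shows that $Y$ is nilpotent. Complete it to an $\mathfrak{sl}_2$-triple in $\fg$, with cocharacter $\nu$. Since $Y$ kills $\bar\xi$ and $\bar v_0(g)$, both have only non-negative weights for $\nu$. The weight zero part of $\bar v_0(g)$ is then $\mathfrak{sl}_2$-invariant. If it were non-zero, the subspace $\lim_{t\to0}\nu(t)\mathfrak s$ would be $\mathfrak{sl}_2$-stable and would contain $(0,Y)$. It would therefore contain $(0,Y'')$ with $Y''$ semisimple and non-zero, which violates the condition. So $\nu$ contracts $\bar v_0(g)$ to $0$, while $(\bar\eta,\bar\xi)$ has a limit. This contradicts $v_0$-semistability and proves \eqref{eq:transv}.

The states at the original point $g$ form an affine space $\mathcal D$ over $R$, of relative dimension $\dim\fg$. The direction of its special fibre is the annihilator of $\mathfrak s$ under the pairing $\langle\kappa,Y'\rangle-\langle\xi,Y''\rangle$, and this direction projects onto $\mathfrak n^\perp\subset\fg$. So \eqref{eq:transv} says that
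\[
 \bG\times\mathcal D\to\fg,\qquad(\gamma,\kappa,\xi)\mapsto\gamma\xi,
\]
is smooth at $(1,\bar\kappa,\bar\xi)$.

Let $\mathcal D^\circ$ be the open subset of the special fibre where \eqref{eq:transv} and $v$-semistability hold. The image of $\bG\times\mathcal D^\circ$ is open in $\fg$ and meets $Z$. So it meets the open orbit $\OO$ of some component of $Z$. By transversality, the inverse image of $\OO$ in $\mathcal D$ is smooth over $R$, of relative dimension $\dim\OO$, at its points in $\mathcal D^\circ$. Choose such a point over $\mathbb C_p$ with transcendence degree $\dim\OO$ over $F$. Hensel's lemma lifts it to the required state.
\end{proof}

\subsection{Hulls}

Fix a faithful self-dual representation of $\bG$ that contains the trivial one. Let $V_d$ be the algebra spanned by $\bG$ in the endomorphisms of its $d$-th tensor power. The duals of the $V_d$ increase with $d$ and exhaust $F[\bG]$. The group $\bH\times\bG$ acts on $V_d$ by left and right multiplication. The \emph{hull} of $g\in\bG(\FF)$ is the smallest $\fj$-stable $R$-submodule of $V_d\otimes\FF$ that contains $g$. It is the lattice
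\[
 \Lambda_g=\mathcal E\,g\,V_{d,R},
\]
where $\mathcal E$ is the $R$-algebra generated by $\cJ$. It is also the $R$-span of $\Gamma g$.

\begin{lemma}
\label{lem:hull}
There is a standard $d$ with the following property. If $\Lambda_g$ takes finitely many values on an internal set $\mathcal T\subset\bG(\FF)$, then $\mathcal T$ meets only finitely many $\Gamma$-orbits.
\end{lemma}

\begin{proof}
Put $n=\dim\bG$. We first show that, for each $g$ and all large $d$,
\begin{equation}
\label{eq:immersion}
 \text{the image of }\fj\cdot g\text{ in }\bar\Lambda_g\text{ has dimension }n .
\end{equation}
Choose a maximal torus of $\bL\times\bG$, and root vectors $X_\alpha$ over $\overline{\FF}$ that complete the bounded elements of its Lie algebra to a basis of $\fj$. Let $\gamma=t\prod_\alpha\exp(t_\alpha X_\alpha)$, where the coordinates of the torus element $t$ and the $t_\alpha$ are elements of $\mathbb C_p$ that are algebraically independent over $F$.

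These parameters generate an extension of $\overline{\FF}$ with the Gauss valuation, so its transcendence degree equals that of its residue extension. By Abhyankar's inequality the same is true of the subfield $\FF(\gamma\cdot g)\cong\FF(\bG)$. By the Poincar\'e--Birkhoff--Witt theorem, the coefficients of $\gamma\cdot g$, as a Laurent polynomial in the parameters, span $\Lambda_g$. So for a linear form $P$ on $V_d\otimes\FF$, the norm of $P$ on $\Lambda_g$ is $\asymp|P(\gamma\cdot g)|$.

Every element of $\FF(\bG)$ is a ratio of such forms when $d$ is large. Hence, for large $d$, the residue of $\gamma\cdot g$ in $\bar\Lambda_g$ has transcendence degree $n$. Its derivatives with respect to the parameters lie in $\bar\gamma(\bar\fj\cdot\bar g)$. This proves \eqref{eq:immersion}.

For given $d$, condition \eqref{eq:immersion} is a countable union of internal conditions on $g$. By saturation one $d$ works for all $g$.

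Now choose a basis in each of the finitely many hulls. Consider the finitely many maps $P\colon\bG\to\mathbb A^n$ obtained by selecting $n$ coordinates in one of these bases. Let $g\in\mathcal T$. By \eqref{eq:immersion}, there is a $P$ such that $Y\mapsto P(\exp(Y)\cdot g)$ has bounded Taylor coefficients and its derivative at $0$ has residual rank $n$. By the inverse function theorem there is a standard $c$ with this property: the set of points of $\Gamma g$ where $P$ is \'etale has an image that contains a ball of radius $1/c$, lying within distance $c$ of the origin. By saturation $c$ can be chosen independently of $g\in\mathcal T$.

The number of isolated points in a fibre of $P$ is bounded, since $P$ has bounded degree. Distinct $\Gamma$-orbits are disjoint. Comparing volumes bounds their number.
\end{proof}

Fix $d$ as in the lemma. Hulls give two further kinds of gauge.

For $g_1\in\bG(\FF)$, let $w_{g_1}$ be the map $\bG\to V_d$ with the lattice $\Lambda_{g_1}$. Then $\|w_{g_1}(g)\|\lesssim1$ if and only if $\Lambda_g\subset\Lambda_{g_1}$.

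Next let $V_d^H$ be the span of $\bH$ in $V_d$. Let $w(g)$ be the exterior power, of order $\dim V_d$, of the map
\[
 V_d^H\otimes V_d\to V_d,\qquad a\otimes b\mapsto agb .
\]
It is equivariant for the actions by right multiplication on $a$ and left multiplication on $b$. Measure it with the lattices $\mathcal E\otimes V_{d,R}$ and $V_{d,R}$. Then $\|w(g)\|$ is the volume of $\Lambda_g$, up to bounded factors. One coordinate of $w(g)$ is the determinant of $b\mapsto gb$, which is $1$ by self-duality. So $w$ is a gauge.

\subsection{A finiteness theorem}

\begin{theorem}
\label{thm:geom}
Suppose that $\bH$ acts coisotropically on $Z$. Then there is a gauge $v$ with the following property. If every element of an internal set $\mathcal T\subset\bG(\FF)$ carries a $v$-semistable state with $\bar\xi\in Z$, then $\mathcal T$ meets only finitely many $\Gamma$-orbits.
\end{theorem}

\begin{proof}
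By Proposition \ref{prop:classes} we can number the classes of generic states $1,\dots,s$. We define gauges $v_1,\dots,v_{s+1}$, taking each exponent $a_i$ as in Lemma \ref{lem:gauge}(2). Put $v_1=v_0^{\otimes a_0}\otimes w$. If class $i$ contains a $v_i$-semistable state, choose one, at $g_i$ say, and put
\[
 v_{i+1}=v_i^{\otimes a_i}\otimes w_{g_i}.
\]
Otherwise put $v_{i+1}=v_i$. Let $v=v_{s+1}$. A state that is semistable for $v_i$ is semistable for every $v_j$ with $j\le i$.

Let $g\in\mathcal T$. By Proposition \ref{prop:lift}, $g$ carries a $v$-semistable generic state, of class $i$ say. This state is $v_i$-semistable, so $g_i$ was defined, and the two states are conjugate. Lemma \ref{lem:gauge}(1) gives
\[
 \|v_j(g)\|\asymp\|v_j(g_i)\|\quad(0\le j\le i),\qquad
 \|v_{i+1}(g)\|\lesssim\|v_{i+1}(g_i)\| .
\]
The cases $j=0,1$ show that $\Lambda_g$ and $\Lambda_{g_i}$ have the same volume up to a bounded factor. The case $j=i$ and the last inequality give $\|w_{g_i}(g)\|\lesssim1$, that is, $\Lambda_g\subset\Lambda_{g_i}$. Hence $\Lambda_g=\Lambda_{g_i}$, and Lemma \ref{lem:hull} applies.
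\end{proof}

\section{Proof of the theorems in Section \ref{sec:intro}}
\label{sec:proof}

\subsection{The bounded multiplicity theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Z=Z(\Pi)$, and suppose that $m(\Pi|_H)=\infty$. Then there is an ultraproduct $\pi$ of irreducible representations of $H$ for which the internal dimension $m$ of $\Hom_H(\Pi,\pi)$ is unbounded. (The value $\infty$ is allowed.) We write $G$, $H$ and $\Pi$ also for their ultrapowers.

\emph{Step 1: choice of scale.}
Let $(\bL,\lambda_0)$ be the regular pair given by Proposition \ref{prop:exist}. Choose standard lattices $\cL\subset\fl$ and $\cB\subset\fg$, and an internal lattice $\cU_0$ spanning the lattice $\cU$ of this pair. Consider the operators
\[
 e=e(p^{6k}\cL\oplus p^{3k}\cU_0,\lambda_0)\ \text{ on }\pi,\qquad
 e'=e(p^{6k}\cB,0)\ \text{ on }\Pi .
\]
For large standard $k$ they are non-zero projectors. Their ranks are bounded, by Proposition \ref{prop:dim} and the admissibility of $\Pi$. By overspill we can fix an unbounded $k$ such that
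\begin{equation}
\label{eq:scale}
 p^{k^2}\rk(e)\rk(e')\le m ,
\end{equation}
and such that every eigenvalue of $\ad\lambda_0$ on $\fu$ has absolute value at least $p^{k^2}$.

Put $\hbar=p^{6k}$, $\lambda=\hbar\lambda_0$ and $\cJ_0=\cL\oplus p^{-3k}\cU_0$. Then $(\bL,\lambda)$ is a regular pair, and its lattice is $\cJ=R\cJ_0$. We apply Section \ref{sec:geom} to this pair.

For $\kappa\in\lambda+\cJ^*$ and $\xi\in\fg_R$, put
\[
 e_\kappa=e(p^{4k}\cJ_0,\kappa/\hbar),\qquad e'_\xi=e(p^{4k}\cB,\xi/\hbar).
\]
These come from types, because $p^{8k}/\hbar$ is infinitesimal. They depend on $\kappa$ modulo $p^{2k}\cJ_0^\perp$ and on $\xi$ modulo $p^{2k}\cB^\perp$, so they determine the residues $\bar\kappa$ and $\bar\xi$. By \eqref{eq:fourier}, $e$ is the sum of the distinct $e_\kappa$ with $\kappa\in\lambda+\cJ_0^\perp$, and $e'$ is the sum of the distinct $e'_\xi$ with $\xi\in\cB^\perp$. Proposition \ref{prop:exist} gives $e_\lambda\pi\ne0$.

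\emph{Step 2: the support of a homomorphism.}
Let $T\in\Hom_H(\Pi,\pi)$, and suppose $e_\kappa Tg\,e'_\xi\ne0$. Then the following hold.
\begin{enumerate}
\item[(a)] There is a state at $g$, defined over $\FF$, with residue $(\bar\kappa,\bar\xi)$. This is \eqref{eq:intertwine}.

\item[(b)] One has $\bar\xi\in Z$. Indeed $\tr e'_\xi\ne0$. By \eqref{eq:HC}, the coset $\xi+p^{2k}\cB^\perp$ meets the cone $Z$.

\item[(c)] The element $\bar\eta\in\fl$ attached to $\bar\kappa$ by Lemma \ref{lem:cross}(2) is nilpotent. Indeed, $\pi$ is irreducible, so $e_\kappa he_\lambda\ne0$ for some $h\in H$. By \eqref{eq:intertwine}, a point with residue $\bar\kappa$ is conjugate to a point with residue $0$. By Lemma \ref{lem:cross}(2),(3), all $\bL$-invariant polynomials without constant term vanish at $\bar\eta$.

\item[(d)] Let $h\in H$ preserve $\cJ$ and $\lambda+\cJ^*$, and let $\gamma\in G$ be standard. Then $e_{\kappa'}T\,hg\gamma^{-1}e'_{\xi'}\ne0$ for some $\kappa',\xi'$ with the same residues as $h\kappa,\gamma\xi$.

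To see this, note that
\[
 (he_\kappa h^{-1})\,T\,hg\gamma^{-1}\,(\gamma e'_\xi\gamma^{-1})\ne0 .
\]
For some standard $c$ we have $p^c\cJ_0\subset h\cJ_0$ and $p^c\cB\subset\gamma\cB$. So the expression stays non-zero if we replace the outer factors by the larger projectors $e(p^{4k+c}\cJ_0,h\kappa/\hbar)$ and $e(p^{4k+c}\cB,\gamma\xi/\hbar)$. Now expand these by \eqref{eq:fourier}.
\end{enumerate}

\emph{Step 3: minima are semistable.}
Let $v$ be the gauge of Theorem \ref{thm:geom}, and fix an internal norm whose unit ball spans its lattice. For $T\ne0$ put
\[
 S(T)=\{g\in G:eTge'\ne0\}.
\]
This set is non-empty, because $T$ is onto and the translates of $e'\Pi$ span $\Pi$. The function $\|v(g)\|$ has discrete non-zero values, and it is bounded below because $v$ has a non-zero constant coordinate. So it attains a minimum on $S(T)$, at $g$ say.

Choose $\kappa,\xi$ with $e_\kappa Tg\,e'_\xi\ne0$. By (a) and (b) we obtain a state at $g$ with $\bar\xi\in Z$. We claim that it is $v$-semistable.

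Suppose not. Take $u$ and $\eta$ as in the definition of semistability. By (b) and (c), all $(\bL\times\bG)$-invariant polynomials without constant term vanish at $(\bar v(ug),\bar\eta,\bar\xi)$. By Fact \ref{fact:HM}, a standard element $(l,\gamma)\in L\times G$ moves this triple as close to $0$ as we like. Apply (d) with $h=lu$. We can then arrange that
\[
 \kappa'\in\lambda+\cJ_0^\perp,\qquad\xi'\in\cB^\perp,\qquad\|v(lug\gamma^{-1})\|<\|v(g)\| .
\]
The first two conditions give $lug\gamma^{-1}\in S(T)$, and the third contradicts minimality. This proves the claim.

\emph{Step 4: counting.}
Let $\mathcal T\subset\bG(\FF)$ be the image of the set of all these minimum points, for all $T\ne0$. It is internal. Let $\Gamma=\exp(p^b\cJ_0)\times\exp(p^b\cB)$, with $b$ a large standard integer. By Theorem \ref{thm:geom}, $\mathcal T$ meets only finitely many $\Gamma$-orbits.

The subgroup $\Gamma'=\exp(\hbar\cJ_0)\times\exp(\hbar\cB)$ has index at most $p^{Ck}$ in $\Gamma$, with $C$ standard. Moving $g$ by $\Gamma'$, or by the kernel of the covering, multiplies $eTge'$ by a scalar. Choose one element $g\in G$ above each $\Gamma'$-orbit that meets $\mathcal T$. Then the linear map $T\mapsto(eTge')_g$ is injective. Hence
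\[
 m\lesssim p^{Ck}\rk(e)\rk(e').
\]
Since $k$ is unbounded, this contradicts \eqref{eq:scale}.
\end{proof}

\subsection{Minimal representations}

\begin{proof}[Proof of Theorems \ref{thm:sym} and \ref{thm:tensor}]
Theorem \ref{thm:sym} follows from Theorem \ref{thm:main} and the first part of Fact \ref{fact:K}.

For Theorem \ref{thm:tensor}, the representation $\Pi_1\boxtimes\Pi_2$ of $G\times G$ has wave front set $\overline{\OO}_{\min}\times\overline{\OO}_{\min}$. The diagonal copy of $G$ has finite index in the inverse image of the diagonal of $\bG(F)$. Now use Theorem \ref{thm:main} and the second part of Fact \ref{fact:K}.
\end{proof}

\begin{proof}[Proof of the assertions in Example \ref{ex:theta}]
(1) Both components of the Weil representation have wave front set $\overline{\OO}_{\min}$, and $V\setminus\{0\}\to\OO_{\min}$ is an equivariant symplectic double covering.

(2) We work over $\overline F$, where $\mathfrak e_8=\fg_2\oplus\mathfrak f_4\oplus(7\otimes26)$ and $\dim\OO_{\min}=58$. Choose short roots $\epsilon_1,\epsilon_2$ of $G_2$ and $\mu_1,\mu_2$ of $F_4$, each pair at an angle of $120^\circ$. The weight $(\epsilon_i,\mu_i)$ has multiplicity one in $\mathfrak e_8$, so it is the restriction of a root $\alpha_i$.

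With $|\alpha_i|^2=2$ we have $|\epsilon_i|^2=2/3$ and $|\mu_i|^2=1$. So the integer $(\alpha_1,\alpha_2)$ lies within $1/3$ of $-5/6$, and it equals $-1$. Thus $\alpha_1,\alpha_2$ generate an $\mathfrak{sl}_3$, whose root spaces lie in $7\otimes26$.

The nilpotent matrices of rank one in this $\mathfrak{sl}_3$ lie in $\OO_{\min}$, and they have arbitrary traceless diagonal. So $\pr(\OO_{\min})$ contains the plane spanned by $(\epsilon_1,\mu_1)$ and $(\epsilon_2,\mu_2)$. A generic point of this plane is regular in $\fg_2$, and exactly six roots of $F_4$ vanish on it. Its orbit therefore has dimension $12+42=54$, and $\dim\pr(\OO_{\min})\ge56$.

At any $x$, the rank of $d\pr$ equals $\dim[\fh,x]$. So the generic $\bH$-orbit in $\OO_{\min}$ has dimension at least $56$. It lies in a fibre of the map $\OO_{\min}\to\fh/\!/\bH$, whose image has dimension at least $2$. Hence the orbit is open in this fibre. Its tangent space then contains $\ker d\pr$, which is its symplectic orthogonal. The action is coisotropic, and Theorem \ref{thm:main} applies.
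\end{proof}

\end{document}
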